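# Aperiodic classes of $C^1$-generic diffeomorphisms: positive entropy and universality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed manifold of dimension at least three and let $H>0$. We construct an open subset of $\mathrm{Diff}^1(M)$ whose generic element realizes, as chain recurrence classes, all aperiodic chain transitive zero-dimensional systems of entropy less than $H$. This determines exactly which zero-dimensional systems occur as aperiodic classes of locally generic diffeomorphisms. In particular, such classes can have positive entropy, which answers a question of Buzzi, Crovisier and Fisher.

## 1. Introduction

Each chain recurrence class of a $C^1$-generic diffeomorphism is either a homoclinic class or is *aperiodic*, meaning that it contains no periodic point [BC]. Which dynamics can an aperiodic class carry?

Bonatti and Díaz [BD2] constructed the first locally generic aperiodic classes, which are odometers. Bonatti and Shinohara introduced flexible periodic points [BS1] and used them to eject periodic orbits and horseshoes from a class [BS2, BS3]. This led to the strongest previous result [BS4]: in dimension three, locally generic aperiodic classes can be minimal and expansive, minimal and not uniquely ergodic, transitive and not minimal, or uniquely ergodic and not transitive.

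Buzzi, Crovisier and Fisher pose as a major question whether entropy vanishes on the aperiodic classes of a generic diffeomorphism [BCF, Problem 1.10]. To my knowledge this has remained open.

A *zero-dimensional system* is a homeomorphism $T$ of a nonempty compact, metrizable, totally disconnected space $X$. It is *chain transitive* if any two points are joined by an $\varepsilon$-pseudo-orbit for every $\varepsilon>0$.

**Theorem.** *Let $M$ be a closed manifold of dimension $d\ge3$ and let $H>0$. There are a nonempty open set $\mathcal U\subset\mathrm{Diff}^1(M)$ and a residual subset $\mathcal R\subset\mathcal U$ with the following property. For every $f\in\mathcal R$, every aperiodic chain transitive zero-dimensional system with $h_{\rm top}<H$ is topologically conjugate to the restriction of $f$ to one of its chain recurrence classes.*

Chain recurrence classes are chain transitive, and $C^1$ diffeomorphisms have finite entropy. The theorem therefore gives a characterization.

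**Corollary 1.** *Let $\dim M\ge3$. A zero-dimensional system is conjugate to an aperiodic class of the generic element of some nonempty open subset of $\mathrm{Diff}^1(M)$ if and only if it is aperiodic, chain transitive and of finite entropy.*

**Corollary 2.** *Let $f\in\mathcal R$. Every ergodic automorphism of a nonatomic Lebesgue probability space with entropy less than $H$ is isomorphic to $f$ on a minimal, uniquely ergodic aperiodic class. In particular, every number in $[0,H)$ is the topological entropy of an aperiodic class of $f$.*

Indeed, by the Jewett–Krieger theorem [K1], such an automorphism has a minimal, uniquely ergodic model on a Cantor set. The variational principle shows that the model has the same entropy.

**Method.** We construct a robust configuration of boxes and return maps that reproduces itself, under arbitrarily small perturbations, over any finer combinatorics of controlled entropy. Self-reproduction is the idea of viral dynamics [B], and isolating the new configuration from the old one is the strategy of [BS3, BS4]. We also use the blender argument of [BD1], a perturbation in the spirit of Newhouse's snake [N], and Krieger's markers [K2].

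Unlike the method of flexible points, ours uses no periodic orbits. Over every itinerary we find a near-tangency, which turns a $C^1$-small perturbation into a large deformation of an unstable disc. We use exponentially many of these near-tangencies at once, each serving a single long orbit segment.

## 2. Schemes and their reproduction

Write points of $\mathbb R^d$ as $(u,z)$, with *planar part* $u=(x,y)$ and $z\in\mathbb R^{d-2}$. Put
$$\mathbb B=[-3,3]\times[-20,20]\times\{|z|\le1\}.$$
We use two large constants $K_0$ and $\gamma$, independent of the diffeomorphism. The value of $\gamma$ is specified in Section 5.

### Strips

Let $K\ge K_0$ and $m=100K$. A *strip* is a set $\{|Y|\le10\}\subset\mathbb B$ contained in $\{|y|\le1/2\}$, where $Y=m(y-c)$ for some $c$. It carries a planar map
$$G(x,y)=\big(Q(x,Y),\ x+P(Y)\big)$$
of one of the six types below. Fix a smooth function $\kappa$ with $0\le\kappa'\le1$, $|\kappa|\le2.8$, and $\kappa(x)=x$ for $|x|\le2.7$.

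- *Standard:* $Q=\kappa(Kx)$. The *regular part* of the strip is $|x|\le2.7/K$.
- *Contracting:* $Q=x/2$ on the regular part $|x|\le1$.
- *Expanding* (two types): $Q=3x/2\pm1/4$ on the regular part $|x|\le1$.
- *Fold:* $Q=x^2/2$ for $|x|\le1$. The regular part is empty.
- *Bend:* $Q=Y/2$ on the regular part $|x|,|Y|\le1$.

For $|Y|\le10$, set $P=Y^2/10$ for the bend and $P=Y$ for the other types. Except for the bend, $Q$ is independent of $Y$. Fix smooth extensions of these functions to all real $x,Y$ such that:

- $|Q|\le2.8$ everywhere, and $|Q|\ge2.5$ for $|x|\ge2$;
- $10\le|P|\le11$ for $|Y|\ge10$;
- $P$ and $Q$ are independent of $Y$ on each of $Y\ge11$ and $Y\le-11$.

### Schemes

A *scheme* $\mathcal S$ consists of:

- a number $K\ge K_0$;
- a finite directed graph $\Gamma$, with an integer *height* $n_e\ge1$ on each edge;
- smooth embeddings $\varphi_v:\mathbb B\to M$ indexed by the vertices, with disjoint images called *boxes*;
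- for each edge $e$, a family of strips *over $e$* in the box of its initial vertex: $J=\lceil K^{1/10}\rceil$ numbered standard strips, and one strip of each other type.

The strips in a box are pairwise disjoint. The *gaps* of a box are the points with $|Y|\ge10$ for all its strips. The *margin* is the union of the gaps and the sets $\{|x|\ge2\}$, over all boxes. Interiors are taken in $M$.

Fix a Riemannian metric on $M$. A diffeomorphism $f$ *realizes* $\mathcal S$ if the following hold on each strip over each edge $e:v\to v'$.

**(S1)** $f^{n_e}$ maps the strip into the interior of the box $v'$, and the intermediate iterates meet no box.

**(S2)** The *branch* $F=\varphi_{v'}^{-1}f^{n_e}\varphi_v$ satisfies $\|F-(G,0)\|_{C^1}<K^{-10}$.

**(S3)** $\|\wedge^3Df^{n_e}\|<K^{-\gamma}$.

These conditions define an open set $\mathcal O(\mathcal S)$. By (S1), the compact *cells*
$$Z(e,j)=f^j(\text{union of the strips over }e),\qquad0\le j<n_e,$$
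are pairwise disjoint.

A *word* is a sequence of branches over a path of $\Gamma$. A point *follows* a word if its successive images lie in the corresponding strips. Time along a word counts branches.

### Reproduction

An *extension* of $\Gamma$ is a finite graph $\Gamma'$ with a homomorphism to $\Gamma$, in which every vertex has incoming and outgoing edges. Its edges inherit heights and strips from their images. Let $h(\Gamma')$ be the exponential growth rate of its number of paths.

Given $N$, a *station* $a$ is a path $a_{-N}\dots a_N$ in $\Gamma'$ together with a number $\ell(a)\in\{N,N+1\}$. Its *block* is $a_0\dots a_{\ell(a)-1}$. A pair $(a,b)$ of stations is a *link* if $b_j=a_{j+\ell(a)}$ whenever both sides are defined.

The graph $\Gamma'[N]$ has the links as vertices, and one edge $(a',a,b)$ from each link $(a',a)$ to each link $(a,b)$. The height of this edge is the total height of the block of $a$.

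Let $\mathcal S'$ be a scheme with graph $\Gamma'[N]$ and parameter $K'=(K/2)^N$. We call the objects of $\mathcal S$ old and those of $\mathcal S'$ new. Let $\mathcal O_\varepsilon(\mathcal S,\mathcal S')$ be the set of diffeomorphisms that realize both schemes and satisfy the following.

**(N1)** The box $(a',a)$ lies in the interior of an old strip over $a_0$. The new strips over $(a',a,b)$ follow an old word over the block of $a$, without meeting the old margin.

**(N2)** Every point of the new gaps has a forward iterate in the interior of the old margin.

**(N3)** The new cells have diameter less than $\varepsilon$.

By compactness, this set is open.

**Proposition.** *Let $f\in\mathcal O(\mathcal S)$ be $C^\infty$, let $\mathcal V$ be a $C^1$-neighborhood of $f$, and let $\varepsilon>0$. Let $\Gamma'$ be an extension with $h(\Gamma')<10^{-5}\log K$. For every large $N$ there is a scheme $\mathcal S'$ as above such that $\mathcal V\cap\mathcal O_\varepsilon(\mathcal S,\mathcal S')\neq\emptyset$.*

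## 3. The Proposition implies the Theorem

We use only schemes satisfying
$$Hn_e\le10^{-5}(\log K-1)\quad\text{for all edges }e.\tag{1}$$
This inequality passes from $\mathcal S$ to $\mathcal S'$ for large $N$, because then $(N+1)(\log K-1)\le N\log(K/2)-1$.

**The initial scheme.** Take one vertex, one loop of height $1$, and a large $K$ satisfying (1). Space the centers of the $J+5$ strips by $100/m$.

Choose smooth functions $\hat P(y)$ and $\hat Q(x,y)$ that agree with $P,Q$ on $|Y|\le11$ around each strip, with $|\hat P|\le11$ and $|\hat Q|\le2.8$. Between strips, first deform $\hat Q$ to the constant $2.5$, then change $\hat P$, and then deform $\hat Q$ to its next value. Thus at every gap point either $|\hat P|\ge10$ or $\hat Q=2.5$. The map
$$(x,y,z)\mapsto\big(\hat Q(x,y)+\epsilon z_1,\ x+\hat P(y),\ \pm\epsilon y,\ \epsilon z_2,\dots,\epsilon z_{d-2}\big)$$
is a diffeomorphism of $\mathbb R^d$. For one choice of sign it preserves orientation, so it agrees near $\mathbb B$ with a compactly supported diffeomorphism. Transplant the latter to a chart of $M$.

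For small $\epsilon>0$, the result realizes a scheme $\mathcal S_0$ and maps its gaps into the interior of its margin. Let $\mathcal U$ be the open set defined by these two properties.

**The residual set.** We build a countable tree of schemes with root $\mathcal S_0$. Consider a scheme $\mathcal S$ at depth $i$ and one of its countably many extensions $\Gamma'$ with $h(\Gamma')<10^{-5}\log K$. By the Proposition, the sets $\mathcal O_{1/(i+1)}(\mathcal S,\mathcal S')$, with $\mathcal S'$ built on $\Gamma'$ and satisfying (1), have dense union in $\mathcal O(\mathcal S)$. Choose countably many of them with the same union, and make these $\mathcal S'$ children of $\mathcal S$.

Remove from $\mathcal U$ the countably many nowhere dense sets left uncovered in this process. What remains is $\mathcal R$.

**Coding.** Fix $f\in\mathcal R$ and a system $(X,T)$ as in the Theorem. A *coding* by $\Gamma$ is a partition of $X$ into clopen sets $X(e,j)$, $0\le j<n_e$, some possibly empty, such that:

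- $TX(e,j)=X(e,j+1)$ for $j<n_e-1$;
- $TX(e,n_e-1)$ lies in the union of the $X(e',0)$ with $e'$ following $e$.

The root has the trivial coding. Suppose that $X$ is coded by the graph of a scheme $\mathcal S_i$ at depth $i$ which $f$ realizes. Let $T_0$ be the first return map to $X_0=\bigcup_eX(e,0)$. Refine the sets $X(e,0)$ to a clopen partition whose elements, and their images before returning to $X_0$, have diameter less than $1/(i+1)$.

The subshift defined by $T_0$ and this partition has entropy at most $h_{\rm top}(T)\max n_e<10^{-5}\log K$. Let $\Gamma'$ have its words of length $n$ as vertices and its words of length $n+1$ as edges. Reading the first letter makes $\Gamma'$ an extension of $\Gamma$, and $h(\Gamma')<10^{-5}\log K$ for large $n$. Since $f\in\mathcal R$, some child $\mathcal S_{i+1}$, with graph $\Gamma'[N]$, satisfies $f\in\mathcal O_{1/(i+1)}(\mathcal S_i,\mathcal S_{i+1})$.

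As $T_0$ is aperiodic, there is a clopen set that meets every orbit and has bounded return times, all at least $N^2$. This is the marker argument of [K2]. Cover $X_0$ by finitely many clopen sets, each disjoint from its first $N^2$ iterates. Add them successively, omitting the points within $N^2$ iterates, forward or backward, of those already chosen.

Every integer $\ge N^2$ is a sum of terms $N$ and $N+1$. So we can enlarge this set to a clopen set whose return times lie in $\{N,N+1\}$. Each of its points determines a station, through its $\Gamma'$-itinerary and its return time. Three consecutive visits determine an edge of $\Gamma'[N]$. This codes $X$ by the new graph, and the induction continues.

**The conjugacy.** Each symbol $(e',j')$ at depth $i+1$ determines a parent symbol $(e,j)$ at depth $i$, with
$$X(e',j')\subset X(e,j),\qquad Z(e',j')\subset Z(e,j).$$
The set $X(e,j)$ of a parent is nonempty, because every edge of $\Gamma'$ occurs in $X$. All diameters tend to zero with the depth.

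Let $Z_i$ be the union of the cells at depth $i$, and let $\Lambda=\bigcap_iZ_i$. Both $X$ and $\Lambda$ are homeomorphic to the space of sequences of symbols in which each term is the parent of the next. This gives a homeomorphism $\Phi:X\to\Lambda$.

To see that $\Phi T=f\Phi$, consider the symbol $(e',j')$ of $p\in X$ at depth $i+1$. If $j'<n_{e'}-1$, then $Tp$ and $f\Phi p$ both have symbol $(e',j'+1)$. Otherwise write $e'=(a',a,b)$. By (N1), both points then have symbol $(e,0)$ at depth $i$, where $e$ is the image of $b_0$. In either case their symbols at depth $i$ agree.

**$\Lambda$ is a whole class.** Being chain transitive, $\Lambda$ lies in a chain recurrence class $\mathcal C$. Let $\mathcal M_i$ be the union of the margins at depths at most $i$. By (N1), it is disjoint from $\Lambda$.

Every point of $\mathcal M_i$ has a positive iterate in the interior of $\mathcal M_i$. For gap points this follows from (N2) or the definition of $\mathcal U$. For strip points with $|x|\ge2$ it follows from (S2) and $|Q|\ge2.5$. By compactness, a sufficiently fine pseudo-orbit that starts in $\mathcal M_i$ returns to it at bounded intervals. Such a pseudo-orbit cannot reach the invariant set $\Lambda$. Hence $\mathcal C\cap\mathcal M_i=\emptyset$.

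A point of $\mathcal C\cap Z_i$ therefore returns to a box in the interior of a strip. So $\mathcal C\cap Z_i$ is forward invariant, and a fixed iterate maps it into its interior relative to $\mathcal C$. Since $f|_{\mathcal C}$ is chain transitive, $\mathcal C\subset Z_i$. This holds for all $i$, so $\mathcal C=\Lambda$. ∎

## 4. Geometry of a scheme

Fix a smooth $f\in\mathcal O(\mathcal S)$ and put $\eta=K^{-10}$. By (S2),
$$DF(v)=\big(Q_xv_x+mQ_Yv_y,\ v_x+mP'v_y,\ 0\big)+O(\eta|v|).$$
For large $K_0$, every branch is $K^{1.01}$-Lipschitz. The following facts come from this formula and the usual graph transform.

**Sheets.** Let $\mathcal Y=\{v\ne0:|v_x|,|v_z|\le|v_y|\}$. A branch other than a bend maps $\mathcal Y$ into $\{|v_x|,|v_z|\le|v_y|/50\}$, and multiplies $|v_y|$ by at least $m-2$.

A *sheet* is a $C^1$ graph $y=\phi(x,z)$ over $|x|\le3$, $|z|\le1$, with $|\phi|\le2$ and $|D\phi|\le2/m$. The preimage of a sheet under a branch other than a bend is a sheet contained in $|Y|\le6$. This follows by solving $x+Y+O(\eta)=\phi(F_x,F_z)$ for $Y$, and it applies to folds too. The points following an infinite word without bends form a sheet. Its tangent vectors are those whose iterates never enter $\mathcal Y$.

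**Strong stable spaces.** Let $\mathcal H=\{v\ne0:|v_z|\le|v_u|\}$. On regular parts $\|DG^{-1}\|\le3$, so $DF$ maps $\mathcal H$ into $\{|v_z|\le K^{-9}|v_u|\}$.

If $q$ follows an infinite word in regular parts, the vectors whose iterates never enter $\mathcal H$ form a subspace $E^{ss}(q)$. It is a graph over the $z$-space with slope at most $K^{-9}$. If the word has no bend, it is tangent to the sheet through $q$.

Strict invariance of the cones gives the following continuity property.

**(C)** Suppose $q_n\to q$ and $q_n$ follows the first $n$ branches of the word of $q$. If unit vectors at $q_n$ stay outside $\mathcal Y$ for $n$ steps, their limits are tangent to the sheet through $q$. If they stay outside $\mathcal H$, their limits lie in $E^{ss}(q)$.

**Plates.** A *plate* is a $C^1$ graph $z=\zeta(u)$ over $\Delta=[-2.6,2.6]\times[-3,3]$, with $|\zeta|\le1/2$ and $|D\zeta|\le K^{-8}$. We identify its points with their planar parts. Its *rim* is the boundary of $[-2.5,2.5]\times[-2,2]$. The rim lies in the interior of the margin.

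Under a standard branch, the regular part of a plate covers a unique plate, which we call its image. The inverse map $g:\Delta\to\Delta$ satisfies $\|Dg\|\le(0.9K)^{-1}$ and preserves the cone
$$\mathcal X=\{|v_y|\le10|v_x|\}.$$
If the plate $\zeta$ is smooth, its image $\tilde\zeta$ satisfies $\|D^2\tilde\zeta\|\le C+\frac12\|D^2\zeta\|$, where $C$ depends only on $f$ and $\mathcal S$.

**Lemma 1.** *Suppose a point $q$ with $|z|\le1/2$ follows $j$ standard branches in their regular parts and ends above $\Delta$. Then it ends within vertical distance $CK^{-\gamma j}$ of the image of any plate under these branches.*

*Proof.* Join the given plate linearly to the horizontal plate through $q$, by plates $S_\theta$, $0\le\theta\le1$. Let $\zeta_\theta$ describe their images and let $g_\theta$ be the inverse maps.

The map $(u,\theta)\mapsto(u,\zeta_\theta(u))$ has three-dimensional Jacobian at least $|\partial_\theta\zeta_\theta|$. It is the composition of $(u,\theta)\mapsto g_\theta(u)\in S_\theta$ with the $j$ branches. The first factor has Jacobian at most $C|\det Dg_\theta|\le C$. By (S3), the branches multiply three-dimensional volume by at most $CK^{-\gamma j}$. Integrate in $\theta$. ∎

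The next lemma is the blender argument.

**Lemma 2.** *Let $q$, with $|x|\le3/4$, follow the contracting branches over an infinite path $\omega$. Let $S$ be a $C^1$ surface through $q$ transverse to $E^{ss}(q)$, and let $n\ge1$. Every neighborhood of $q$ in $S$ contains a disc that follows a word over an initial part of $\omega$, in regular parts, and is mapped diffeomorphically onto a plate. The word consists of at least $n$ contracting branches, then expanding branches, then one standard branch.*

*Proof.* Take a curve in $S$ through $q$ transverse to the sheet through $q$. For large $j$, the first $j$ branches map a subarc, shrinking to $q$, onto a graph over $|y|\le3$ that has slope at most $1/50$ and lies in $|x|\le1/3$.

The image of any such graph under one of the two expanding branches contains another such graph. Use $3x/2-1/4$ if $x\ge0$ at $y=0$, and $3x/2+1/4$ otherwise. Hence the subarc contains a point $q_j$ that follows expanding branches forever after time $j$, within $|x|\le1/3$. By (C), $S$ is transverse to $E^{ss}(q_j)$ for large $j$.

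Small neighborhoods of $q_j$ in $S$ therefore become graphs tangent to $\mathcal H$. On these graphs, the inverse expanding branches contract by a factor less than $3/4$, and preimages of $[-1,1]^2$ lie in its interior. So some iterate of any neighborhood of $q_j$ contains a graph over $[-1,1]^2$. One standard branch then produces a plate. ∎

We now find the near-tangency. Property (W1) below says that one direction of a plate is almost strongly stable. Property (W2) says that the direction least expanded in the future is transverse to that one.

**Lemma 3.** *Let $S$ be a plate, $\omega$ an infinite path starting at its box, and $\theta>0$. There are a word $W$ over an initial part of $\omega$, a number $|\alpha|\le1/100$, and a disc $D\subset S$ as follows. The word begins with a fold and contains no other fold. The disc follows $W$ within $|x|<1.5$, and the composition $F_W$ maps it diffeomorphically onto a plate $S^W$, with inverse $g$. Moreover:*

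**(W1)** *At each point of $D$, and for each $(d-2)$-plane $E$ disjoint from $\mathcal H$, the plane $DF_W^{-1}E$ contains a vector within $\theta$ of the tangent vector to $S$ above $(1,\alpha)$.*

**(W2)** *$Dg$ maps $\mathcal X$ into $\{|v_x|\le|v_y|/2\}$.*

**(W3)** *A path of finite length, in the rectangle bounded by the rim of $S$, joins that rim to $g(\text{rim of }S^W)$. Each of its points follows an initial part of $W$, through interiors of strips, into the interior of the margin.*

*The same $W$ and $\alpha$ work for all plates $C^1$-close to $S$, with locally uniform bounds.*

We call such a word a *window*.

*Proof.* **The fold.** Let $\Sigma$ be the sheet of points that follow the fold and then contracting branches along $\omega$. Let $\Sigma'$ be the sheet of this word with the fold deleted, and let $F$ be the fold.

Parametrize $S\cap\Sigma$ by $x\in[-1,1]$. Its tangent is $v(x)=(1,\alpha(x),\cdot)$ with $|\alpha(x)|\le3/m$. Its image lies in $|x|\le3/4$, so $E^{ss}$ is defined there. Inside $T\Sigma'$, the hyperplane $E^{ss}$ has an equation $v_x=\lambda(v_z)$, with $\lambda$ continuous and $\|\lambda\|\le1$. The continuous function
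$$(DFv)_x-\lambda\big((DFv)_z\big)=x+O(\eta)$$
changes sign. Let $q\in S$ correspond to its largest zero, and let $\alpha$ be the slope there. Then $DFv\in E^{ss}(Fq)$.

At points $q'$ of the curve just to the right of $q$, the surface $F(S)$ is transverse to $E^{ss}$. Indeed, its tangent plane is spanned by $DFv\in T\Sigma'\setminus E^{ss}$ and a vector of $\mathcal Y$.

Apply Lemma 2 at $Fq'$. We obtain a word $W_1$ beginning with the fold, and a disc $D_1\subset S$ that it maps onto a plate $S_1$. We may take $D_1$ arbitrarily close to $q$, with arbitrarily many contracting branches. By (C), property (W1) then holds with $\theta/2$ in place of $\theta$. By invariance of $\mathcal H$, it continues to hold for any continuation of $W_1$ followed in regular parts.

**The bend.** Push the tangent field of $S$ above $(0,1)$ forward to $S_1$. This gives a continuous field $v_1\in\mathcal Y$, which we normalize to have $y$-component $1$.

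Now let $F$ be the bend over the next edge of $\omega$. Let $\Sigma''=\{y=\phi(x,z)\}$ be the sheet of the contracting branches after it, so $|\phi|\le1/2$. The points of $S_1$ mapped into $\Sigma''$ satisfy
$$x+Y^2/10+O(\eta)=\phi(F_x,F_z).\tag{2}$$
For $|Y|\le1$ they form a curve $x=x(Y)$ in the regular part, whose image lies in $|x|\le3/4$. Along it,
$$(dy-d\phi)(DFv_1)=mY/5+O(1).$$
So $DFv_1$ is tangent to $\Sigma''$ at the image of some point $q_1$ with $|Y|<1$. There $F(S_1)$ is tangent to $\mathcal H$, hence transverse to $E^{ss}$, and $TF(S_1)\cap T\Sigma''=\mathbb R\,DFv_1$.

Lemma 2 at $Fq_1$ gives a word $W_2$ and a disc. Let $W$ consist of $W_1$, the bend, and $W_2$. Let $D\subset D_1$ be the preimage of this disc.

Consider a vector tangent to $S^W$ above $\mathcal X$. None of its preimages along $W_2$ lies in $\mathcal Y$. Take the disc small and the contracting part of $W_2$ long. By (C), the preimage at the start of $W_2$ is then almost parallel to $DFv_1$. Its preimage in $S$ is therefore almost parallel to $(0,1)$, which gives (W2) with room to spare.

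**The path.** The preimage of the sheet $\{y=2\}$ under $W_1$ meets $S$ in a curve joining the rim of $S$ to the preimage of the rim of $S_1$.

Next, let $y=\phi(x,z)$ be the preimage of $\{y=2\}$ under $W_2$. Equation (2) with this $\phi$ defines a curve $x=x(Y)$ in $S_1$, since the difference of its two sides has $x$-derivative $1+O(1/K)$. This curve contains the preimage of $(0,2)\in S^W$. From that point it reaches $x=-2.5$, on the rim of $S_1$, before $Y=6$.

Join the two curves along the rim of $S_1$, pulling everything back to $S$. Every point of the resulting path is mapped to a rim or to $\{y=2\}$. This proves (W3).

All the conditions obtained are open and concern finitely many iterates of compact sets. For a nearby plate, use the same planar path with a short correction at its end. ∎

## 5. Proof of the Proposition

Choose $\theta>0$ so that $f\circ h\in\mathcal V\cap\mathcal O(\mathcal S)$ whenever $h$ is supported in the interiors of the boxes and is $10^4\theta$-close to the identity in the $C^1$ norm of the charts.

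The images of the plates $\{z=0\}$ under standard words have bounded $C^2$ norm, so they have compact $C^1$-closure. By Lemma 3 and compactness, finitely many windows serve all these plates and all infinite paths. Let $k_0$ bound their lengths.

From now on $N\to\infty$. Positive constants $c,C$ may depend on all previous choices, but not on $N$. Set
$$L=K^N,\qquad k_1=\lfloor N/1000\rfloor,\qquad k=k_0+k_1,$$
$$R=L^{-0.05},\qquad\rho=L^{-0.1},\qquad r=L^{-1.2},\qquad\delta=L^{-\gamma/2000}.$$
For large $K_0$ we have $L^{0.99}\le K'\le L$.

In bounds of the form $L^{O(1)}$, the exponent will be an absolute constant, independent of $\gamma$. Only finitely many such exponents occur. We fix $\gamma$ so large that $\delta^{1/8}L^{O(1)}=o(L^{-10})$ for all of them. A quantity is *negligible* if it is at most $\delta^{1/4}L^{O(1)}$.

Fix a smooth cutoff $\beta:\mathbb R\to[0,1]$ with $\beta=1$ on $[-1,1]$, $\beta=0$ outside $[-2,2]$, and $|\beta'|\le2$.

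### Step 1. A word for each station

There are at most $L^{3\cdot10^{-5}}<J^{k_1}$ stations. Give them distinct labels in $\{1,\dots,J\}^{k_1}$.

For a station $a$, let $S_a=\{z=\zeta_a(u)\}$ be the image of $\{z=0\}$ under the standard branches numbered $1$ over $a_{-k_1}\dots a_{-1}$. Choose one of our windows $W_a$ for $S_a$ and a path beginning with the block of $a$. Let $\alpha_a$ be its slope.

Extend $W_a$ by standard branches to a word $I_a$ over the block of $a$. At times $k_0,\dots,k-1$, their numbers spell the label of $a$. All the others have number $1$.

For $|W_a|\le j\le\ell(a)$, the first $j$ branches map a disc of $S_a$ onto a plate. Let $g_a^j:\Delta\to S_a$ be the inverse, and put $g_a=g_a^{\ell(a)}$. Then
$$cK^{-1.01j}|v|\le|Dg_a^jv|\le C(0.9K)^{-j}|v|.\tag{3}$$
If $(a,b)$ is a link, Lemma 1 shows that the final plate of $a$ is within $\delta$ of $S_b$.

Put $p_a=g_a(0,2)$. Introduce coordinates $(s,t)$ on $S_a$ by $u=p_a+s(1,\alpha_a)+t(0,1)$. For a link $(a,b)$, use the coordinates of $b$ in the source of $g_a$ and those of $a$ in its target. By (W2),
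$$Dg_a\{|v_t|\le|v_s|\}\subset\{|v_s|\le|v_t|\}.\tag{4}$$

In the plate reached after $W_a$, consider the points that follow the rest of $I_a$ to $\{y=2\}$. They lie on a sheet, so they form a curve tangent to $\mathcal X$ that crosses the plate and meets its rim. By (W2), its preimage in $S_a$ is a smooth graph
$$s=\tau_a(t),\qquad\tau_a(0)=0,\qquad|\tau_a'|\le1,$$
defined at least for $|t|\le c$. We also write $\tau_a$ for this curve.

### Step 2. The available perturbations

Let $B_a\subset\mathbb R^d$ be the ball of radius $L^{-0.04}$ about $p_a$. For the first $k$ branches, its points stay within $o(1)$ of the orbit of $p_a$. They follow $I_a$ and avoid the margin during that time. Since the labels differ, the balls are pairwise disjoint. Each lies in a fold strip.

Write $F^k$ for the composition of these branches, and define
$$\pi_a=g_a^k\circ(\text{planar part of }F^k):B_a\to S_a.$$
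By (3), $S_a\cap B_a\subset g_a^k(\Delta)$, so $\pi_a$ is the identity on $S_a\cap B_a$. The chain rule gives $\|\pi_a\|_{C^2}\le CkK^{4.04k}\le L^{0.01}$. Lemma 1 gives
$$|F^k(q)-F^k(\pi_aq)|\le\delta.\tag{5}$$

Put $\Theta_a(u,z)=(\pi_a(u,z),\,z-\zeta_a(u))$. The kernel of $D\pi_a(p_a)$ has the form $DF_{W_a}^{-1}E$, with $E$ disjoint from $\mathcal H$. Its angle with $S_a$ is thus at least $c$, and $\|D\Theta_a(p_a)^{\pm1}\|\le C$. Since $D\Theta_a$ varies by $o(1)$ on $B_a$, the map $\Theta_a$ is a chart there. By (W1), there is a vector $\nu_a$ with
$$|\nu_a|\le\theta,\qquad D\pi_a(p_a)\nu_a=(1,\alpha_a).$$

Suppose we are given smooth functions $\chi_a(s,t)$, with $|D\chi_a|\le100$ and $\chi_a=s$ outside $\{|s|,|t|\le2R\}$. For $q=(u,z)\in B_a$, with $u$ of coordinates $(s,t)$, set
$$\mu(q)=(\chi_a(s,t)-s)\,\beta\big(|z-\zeta_a(u)|/R\big),$$
$$h(q)=\Theta_a^{-1}\big(\Theta_a(q)+\mu(q)\,D\Theta_a(p_a)\nu_a\big).$$
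Let $h$ be the identity outside the balls. Then $Dh=I+\nu_a\otimes d\mu+o(1)$ and $|d\mu|\le2000$. So $h$ is a diffeomorphism, and
$$f'=f\circ h\in\mathcal V\cap\mathcal O(\mathcal S).$$
On $S_a\cap B_a$ we have exactly
$$\pi_a\big(h(s,t)\big)=\big(\chi_a(s,t),\,t\big).\tag{6}$$
It remains to choose the functions $\chi_a$.

### Step 3. Paths of escaping points

For each station $b$, put
$$\chi_b^0=s-\beta(s/R)\,\beta(t/R)\,\big(s-\tau_b(t)\big).$$
The corresponding map (6) fixes $\tau_b$ and collapses the square $\Pi_b=\{|s|,|t|\le R\}$ onto it.

For the links $w=(a,b)$ ending at $b$, choose points $o_w=(s_w,0)\in\Pi_b$ with $|s_w|\le R/4$ and mutual distances at least $\rho$. Define
$$t_w=t(g_ao_w),\qquad y_w(u)=\frac{t(g_au)-t_w}{r}.$$
By (3) and (4), $y_w$ is strictly monotone in $s$, its level curves are $1$-Lipschitz graphs over $t$, and
$$|\partial_sy_w|\ge cL^{0.19},\qquad|Dy_w|=o\big(1/(rK')\big).\tag{7}$$
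Hence the set $\{|y_w|\le20,\ |t|\le2L^{-1/2}\}$ lies within $o(\rho)$ of $o_w$. Call its subset $\{|y_w|\le1,\ |t|\le2L^{-1/2}\}$ the *zone* of $w$.

We will only use perturbations from Step 2 with $\chi_b=\chi_b^0$ outside the zones. Call $u\in S_a$ *lost* if, for every such perturbation, every $q\in B_a$ with $\pi_a(hq)=u$ has a forward $f'$-iterate in the interior of the old margin.

**Lemma 4.** *Let $w=(a,b)$ be a link.*

*(a) Every point within $100r$ of $\tau_a$ is lost.*

*(b) If $u\in\Pi_b$ lies in no zone, then $g_a(u)$ is lost.*

*(c) Let $10\le|\lambda|\le11$, and let $u_\lambda\in\Pi_b$ be the point with $t=0$ and $y_w=\lambda$. There is a path from $p_a$ to $g_a(u_\lambda)$, of length at most $L^{-0.9}$, such that $(s+s',t+t')$ is lost whenever $(s,t)$ is on the path, $|s'|\le20r$ and $|t'|\le8r$.*

*Proof.* The word $I_a$ has no fold after time $0$, so an orbit following it does not meet the support of $h$ again before the word ends. By (5), from time $k$ on, the orbits of $hq$ and $\pi_a(hq)$ are at negligible distance as long as they follow $I_a$. Moving the starting point by $O(r)$ moves the orbit by at most $CrL^{1.01}=CL^{-0.19}$. The reference orbits below lie in $|Y|\le6$, so these errors do not change the strips visited.

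(a) The orbit ends within $o(1)$ of $\{y=2\}$, in the interior of the margin.

(b) The orbit ends at a point $q'$ at negligible distance from $u\in S_b$. By (6), $\pi_b(hq')$ is at negligible distance from $\tau_b$. Apply (a) at $b$.

(c) We join $(0,2)$ to $u_\lambda$ in $S_b$ by a path with four parts.

1. Follow the rim of $S_b$, then the path (W3), then the preimage of the rim of the plate reached after $W_b$, until meeting $\tau_b$.
2. Follow $\tau_b$ toward $p_b$ until $|t|=R/2$.
3. Move parallel to the $s$-axis to $s=s_w\pm\rho/3$, on the side of $u_\lambda$. Then move parallel to the $t$-axis to $t=0$.
4. Follow the $s$-axis to $u_\lambda$.

This path has length at most $C$. By (3), its image under $g_a$ has length at most $L^{-0.9}$. Each point considered in (c) equals $g_a(u')$, with $u'$ within $CL^{-0.19}$ of a point $u$ of the path. The orbit under consideration arrives at negligible distance from $u'$.

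On part 1, all points within distance $c$ of $u$ follow an initial part of $W_b$ into the interior of the margin. They therefore lie in none of the balls, and $h$ does not affect them.

On part 2, put $j=\lfloor0.06N\rfloor$. The set $g_b^j(\Delta)$ contains $p_b$ and has diameter $o(R)$, so it does not contain $u$. Thus the unperturbed orbit of $u$, which follows $I_b$, reaches $|x|>2.6$ by time $j$. Every point within $2L^{-0.08}$ of $u$ then enters the interior of the margin, since $K^{1.01j}L^{-0.08}\to0$.

Moreover $h(u)=u$. Indeed, $u$ follows $I_b$ and so lies in no ball other than $B_b$, and $\chi_b=s$ at $u$. As $h$ is $2$-Lipschitz, the same conclusion holds for $f'$ on the $L^{-0.08}$-neighborhood of $u$.

On part 3, $u'$ lies in $\Pi_b$ and in no zone, so (b) applies. On part 4, $u'$ is far from the other zones, and $|y_w(u')|\ge10-8>1$. Again (b) applies. ∎

### Step 4. Coordinates for the new boxes

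For each link $w=(a,b)$, we shall construct a smooth function $P_w$ supported in $[-1/2,1/2]$ such that
$$r|P_w|\le\tfrac12L^{-1/2},\qquad|P_w'|\le CK',\qquad|P_w''|\le L^{O(1)}.\tag{8}$$
Given this function, put $x_w=t/r-P_w(y_w)$. By (7), $|Dx_w|\le2/r$.

The pair $(x_w,y_w)$ is a coordinate system. Let $\psi_w:[-4,4]\times[-20,20]\to\Pi_b$ be its inverse. Its image lies within $o(\rho)$ of $o_w$. By the definition of $y_w$,
$$g_a\psi_w(x,y)=\big(\sigma_w(x,y),\ t_w+ry\big)$$
for some function $\sigma_w$. We claim that
$$|\partial_x\sigma_w|=o(r/K'),\qquad|\partial_y\sigma_w|\le2r.\tag{9}$$

The vector $\partial_x\psi_w$ is tangent to a level curve of $y_w$ and has $t$-component $r$. Its norm is at most $2r$, so (3) gives the first bound. Next, $\partial_y\psi_w=A+P_w'\,\partial_x\psi_w$, where $A$ is parallel to the $s$-axis and $dy_w(A)=1$. The vector $Dg_aA$ has $t$-component $r$, so by (4) its $s$-component is at most $r$ in absolute value. The other term contributes $o(r)$. This proves (9).

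Define the new box $w$, in the old chart, by
$$\varphi_w(x,y,z)=\big(\psi_w(x,y),\ \zeta_b(\psi_w(x,y))+\delta^{1/4}z\big).$$
These boxes are pairwise disjoint, and the box $w$ lies in $B_b$.

### Step 5. The new return maps

Fix a link $v=(a',a)$. We define $P_v(y)$ together with a function $\xi_v(x,y)$, for $|x|\le4$, by prescribing the pair $(\xi_v,rP_v)$ on consecutive $y$-intervals starting at $y=0$.

A *move* is a convex interpolation between two prescribed values of this pair. It takes place over an interval of length $1/K'$ and uses a fixed smooth step function that is flat at both ends.

For each link $w=(a,b)$ we need $\lceil K'^{1/10}\rceil+5$ strips over $(a',a,b)$. Consider one of them, and let $P,Q$ be the functions of its type with parameter $K'$. We create it by the following *excursion*, which starts and ends at the value $(0,0)$.

1. Take the path of Lemma 4(c) with $\lambda=P(-11)$. Choose at most $L^{0.3}+2$ successive points on it, including its ends, with consecutive distances at most $r$. Move through their coordinates $(s,t)$ in order. Make one more move to the value of (10) below at $Y=-11$.
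2. On the next interval, parametrized by $Y=100K'(y-y_*)\in[-11,11]$, set
$$\xi_v=\sigma_w\big(Q(x,Y),\,x+P(Y)\big),\qquad rP_v=t_w+rP(Y).\tag{10}$$
The new strip is $|Y|\le10$.
3. Return to $(0,0)$ in the same way, using the path with $\lambda=P(11)$.

Perform all these excursions in succession. Before the first and after the last, make one move connecting $(0,0)$ with $(\tau_a(rx),0)$, and keep the latter value for all remaining $y$. The total length used is at most
$$CL^{3\cdot10^{-5}}L^{0.1}L^{0.3}/K'=o(1),$$
so everything fits in $[-1/2,1/2]$.

The prescription for $P_v$ does not involve any $\sigma_w$. We can therefore define all the $P_v$ first, and they satisfy (8). They determine the $\sigma_w$, and then the $\xi_v$.

Since $\psi_w(0,\lambda)=u_\lambda$, the moves adjacent to (10) leave $P_v$ constant. By (9), they change $\xi_v$ by at most $9r$. Using (9) and $|Q_x|\le K'$, we get
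$$|\xi_v|\le L^{-1/2},\qquad|\partial_x\xi_v|\le3r,\qquad|\partial_y\xi_v|\le CrK'.\tag{11}$$

Put $\bar x_v=\frac43\kappa(\frac34x_v)$. This function takes values in $[-4,4]$ and equals $x_v$ when $|x_v|\le3.6$. Summing over the links $v$ that end at $a$, define
$$\chi_a=\chi_a^0+\sum_v\beta(L^{1/2}t)\Big[\xi_v(\bar x_v,y_v)-\tau_a\big(r\bar x_v+rP_v(y_v)\big)\Big].$$
Each bracket vanishes for $|y_v|\ge1/2$, so each term is supported in its own zone. Each bracket has size at most $2L^{-1/2}$. By (7), (8) and (11), its derivative has norm at most $8+o(1)$. Thus $|D\chi_a|\le100$, and these functions define a perturbation $f'$ to which Lemma 4 applies.

For $|x|\le3$ and $|y|\le20$ we have $\chi_a\circ\psi_v=\xi_v$. So (6) gives
$$\pi_ah\psi_v(x,y)=\Psi_v(x,y):=\big(\xi_v(x,y),\ rx+rP_v(y)\big).$$
Consequently $\pi_ah\varphi_v(x,y,z)$ is at negligible distance from $\Psi_v(x,y)$. On the interval (10),
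$$\Psi_v=g_a\circ\psi_w\circ G',\tag{12}$$
where $G'$ is the planar map prescribed for the new strip.

### Step 6. Verification

**(N2).** It suffices to show that, at a gap point, every point within $r$ of $\Psi_v(x,y)$ is lost. There are three cases.

- Outside the excursions, $\Psi_v$ is within $10r$ of $p_a$. Lemma 4(a) applies.
- During a move of an excursion, $\Psi_v$ differs from a point of the path by at most $9r$ in $s$ and $4r$ in $t$. Lemma 4(c) applies.
- For $10\le|Y|\le11$, formula (12) shows that the points in question are $g_a(u)$, with $u$ within $o(\rho)$ of $o_w$ and $|y_w(u)|\ge6$. Lemma 4(b) applies.

**(N1), (S1) and (S2).** Let $q=\varphi_v(x,y,z)$ lie in a new strip over $(a',a,b)$. By (5) and (12), its $f'$-orbit follows $I_a$ and avoids the old margin. It ends at a point whose planar part is at negligible distance from $\psi_wG'(x,y)$. By Lemma 1, this point is within vertical distance $\delta$ of $S_b$. Hence the new branch $F'=(F'_u,F'_z)$ satisfies
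$$\|F'_u-G'\|_{C^0}\le\delta^{1/4}L^{O(1)},\qquad\|\delta^{1/4}F'_z\|_{C^0}\le\delta.\tag{13}$$
In particular, its image lies in the interior of the box $w$. Its intermediate iterates meet no fold strip, hence no new box. This proves (N1) and (S1).

Both functions in (13) have $C^2$ norm $L^{O(1)}$. Indeed, a composition of at most $N+1$ old branches has $C^2$ norm at most $CNL^{2.02}$. The chain rule and the inverse function theorem then give bounds $L^{O(1)}$ for $g_a$, $\Theta_a^{\pm1}$, $\psi_v^{\pm1}$ and $\psi_w^{\pm1}$. By (10), the same holds for $h$ on the new strip. The functions $\zeta_a,\zeta_b$ have bounded $C^2$ norm.

The strip is convex, has bounded diameter, and contains a ball of radius $L^{-2}$. On it, Taylor's formula gives $\|D\phi\|_{C^0}\le L^{O(1)}\|\phi\|_{C^0}^{1/2}$ for any function with $\|\phi\|_{C^0}\le1$ and $\|\phi\|_{C^2}\le L^{O(1)}$. Applying this to (13) yields
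$$\|F'-(G',0)\|_{C^1}\le\delta^{1/8}L^{O(1)}<L^{-10}\le K'^{-10}.$$
This is (S2).

**(S3).** A new branch consists of $h$ and at least $N$ old branches. The norm of its third exterior power, in the metric of $M$, is at most $CK^{-\gamma N}<K'^{-\gamma}$.

**(N3).** Consider all the strips over $(a',a,b)$. They lie in $B_a$, so up to time $k$ their union has images of diameter $o(1)$. After time $k$, these images are at negligible distance from sets obtained by applying contracting inverse standard branches to the image of $\psi_w$. That image has diameter $o(\rho)$. Since the old heights are bounded, every new cell has diameter $o(1)$.

Thus $f'\in\mathcal V\cap\mathcal O_\varepsilon(\mathcal S,\mathcal S')$ for all large $N$. This proves the Proposition, and with it the Theorem. ∎
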